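# The least entropy of a non-flat self-shrinker

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n\ge2$, the round sphere has the least entropy among all non-flat self-shrinking hypersurfaces of $\mathbb R^{n+1}$, including noncompact and singular ones. Colding, Ilmanen, Minicozzi and White conjectured this for $n\le 6$, and it was known for $n=2$. We also prove that every non-flat self-shrinker, of any dimension and codimension, has entropy greater than $16/15$. This gives a dimension-free volume gap for minimal submanifolds of spheres, and dimension-free density thresholds in the regularity theorems of Allard and White.

## 1. Introduction

Self-shrinkers, the solutions of $\mathbf H=-x^\perp$, model the singularities of mean curvature flow. Li and Wei [LW] proved classification and gap theorems for them under pointwise hypotheses, such as a parallel principal normal and pinching of $|A|^2$. A general singularity need not satisfy such hypotheses, but its entropy is always bounded by that of the initial data. We study the first gap for the entropy.

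Put $\rho(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$. A *shrinker* is a nonzero integral $n$-varifold $V$ in $\mathbb R^N$, $N>n\ge1$, with $\mathbf H=-x^\perp$. Equivalently,
$$\int(\operatorname{div}_T X-x\cdot X)\,\rho\,dV(x,T)=0\qquad\text{for all }X\in C^1_c(\mathbb R^N;\mathbb R^N).\tag{1.1}$$
This includes smooth properly immersed self-shrinkers, stationary integral cones, and the time slices of tangent flows. We call $V$ *flat* if it is a plane of multiplicity one.

The Colding–Minicozzi entropy [CM1] of a shrinker equals $F(V)=\int\rho\,d\|V\|$. Flat shrinkers have $F=1$. By [St], the numbers $\lambda_n=F(\mathbb S^n(\sqrt n))$ satisfy
$$2>\lambda_1>\tfrac32>\lambda_2=\tfrac4e>\lambda_3>\cdots,\qquad\lambda_n\to\sqrt2 .$$

**Theorem A.** *Let $n\ge2$. Every non-flat $n$-dimensional shrinker $V$ in $\mathbb R^{n+1}$ satisfies $F(V)\ge\lambda_n$. Moreover, there is $\delta_n>0$ such that $F(V)\ge\lambda_n+\delta_n$ unless $V$ is $\mathbb S^n(\sqrt n)$ with multiplicity one.*

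**Theorem B.** *Every non-flat shrinker, of any dimension and codimension, satisfies*
$$F(V)\ \ge\ \lambda_*:=1+\frac{3}{16e}\ >\ \frac{16}{15}.$$

**Corollary C.**

1. *A closed minimal immersion $M^m\to\mathbb S^{N-1}$ that is not totally geodesic has volume at least $\lambda_*\operatorname{Vol}(\mathbb S^m)$.*
2. *A stationary integral varifold in an open subset of $\mathbb R^N$ is smooth near every point of its support where the density is less than $\lambda_*$.*
3. *Consider a smooth, properly embedded mean curvature flow of finite entropy on $[0,T)$. Every singular point at time $T$ has Gaussian density at least $\lambda_*$. For hypersurfaces of dimension $n\ge2$ the density is at least $\lambda_n$, and this is sharp.*

To deduce the corollary, apply the theorems to the cone over $M$, to a tangent cone, and to a tangent flow. In the last two cases, conclude with the regularity theorems of Allard [Al] and White [W2].

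### Previous results

Colding, Ilmanen, Minicozzi and White [CIMW] proved Theorem A for smooth closed shrinkers. They conjectured that, for $n\le6$, the sphere has the least entropy among all non-flat shrinkers. The closed case was developed further in [BW1, Zh, KZ, HW]. Bernstein and Wang [BW2] proved the conjecture for $n=2$. For $n\ge3$ it has remained open; see [LZ, Conjecture 1.3].

Among noncompact shrinkers, minimal hypercones with smooth link are well understood. Ilmanen and White [IW] treated topologically nontrivial minimizing cones. The sharp density bound, the Solomon–Yau conjecture, is proved in the recent preprint [OA].

In higher codimension, Colding and Minicozzi [CM2] conjectured that for $n\le 4$ the round cylinders have the lowest entropies. S. Wang [Wa] recently proved the sharp bound for embedded two-spheres. The general gaps known before depend on the dimension. For Corollary C(1), the first is due to Cheng, Li and Yau [CLY]. The best bound we know that is uniform in the codimension is $1+\varepsilon_m$ with $\varepsilon_m$ of order $m^{-3}$, due to Ge and Li [GL].

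We do not obtain the sharp constant in higher codimension. The best universal constant lies between $\lambda_*$ and $\sqrt2$.

### Method

Both proofs study a non-flat shrinker of least entropy.

For Theorem A we adapt the strategy of [OA] for minimal hypersurfaces of spheres. One applies Lorentz boosts to the graph of a signed distance function, and then uses an extra unstable direction to lower the resulting family. The point here is that the Gaussian weight has a Lorentz-invariant extension, for which the shrinker equation gives exactly the required area bound. The boosted functions solve the eikonal equation, so we can use Allen–Cahn min–max (compare [Gu]) on the noncompact Gaussian space. The lowering step follows an idea of Marques and Neves [MN]. No theorem of [OA] is used.

For Theorem B we use the heat supersolutions of [CLY] and [Wa]. We keep their error term and bound it from below using the Gauss map. None of the constants in this estimate depends on the dimension.

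## 2. Shrinkers of least entropy

We use the following standard facts about a shrinker $V$ [Hu, Il, W1, CM1].

**(F1)** The varifolds $V_t=\sqrt{-2t}\,V$, $t<0$, form an integral Brakke flow, and $V$ has Euclidean volume growth. Hence (1.1) holds for constant fields and for $X=x$, which gives
$$\int x\rho\,d\|V\|=0,\qquad\int|x|^2\rho\,d\|V\|=nF(V).\tag{2.1}$$

**(F2)** Huisken's integral
$$\int(4\pi(t_0-t))^{-n/2}e^{-|x-x_0|^2/4(t_0-t)}\,d\|V_t\|$$
is nonincreasing for $t<\min(t_0,0)$, and tends to $F(V)$ as $t\to-\infty$. So every Gaussian integral of $V$, of any centre and scale, is at most $F(V)$.

If $t_0\le0$, the limit $\Theta(x_0,t_0)$ as $t\uparrow t_0$ is either $0$ or the entropy of a shrinker. If $\Theta(x_0,t_0)=F(V)$, then $\mathbf H=-(x-x_0)^\perp/2(t_0-t)$ on $V_t$ for almost every $t<t_0$. Finally, $\Theta(x,-\frac12)$ is the usual density of $V$ at $x$, so $F(V)\ge1$.

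**(F3)** There is $\varepsilon(n,N)>0$ such that $F(V)<1+\varepsilon$ implies that $V$ is flat. Indeed, $V$ is then smooth by [Al]. By [W2] the flow has bounded curvature near $(0,0)$, so $A=0$ by self-similarity.

Let $\Lambda(n,N)$ be the infimum of $F$ over non-flat $n$-dimensional shrinkers in $\mathbb R^N$. Then $1<\Lambda(n,N)\le\lambda_n<2$. By Allard's compactness theorem, a sequence of shrinkers with bounded $F$ has a convergent subsequence. By (2.1), no Gaussian mass is lost at infinity. So the infimum is attained by a non-flat shrinker, which we call a *minimizer*.

**Lemma 2.1.** *We have $\Lambda(1,N)=3/2$. For $n\ge2$, every minimizer $V$ is of one of the following types.*

* **(a)** *$V$ splits off a line. In this case $\Lambda(n,N)\ge\Lambda(n-1,N-1)$.*
* **(b)** *$V$ does not split, $n\ge3$, and $V$ is a multiplicity-one cone. Its link is a smooth, closed, connected, embedded minimal submanifold of the sphere that is not totally geodesic.*
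* **(c)** *$V$ does not split, and is a smooth, connected, properly embedded submanifold of multiplicity one with $|A|\le C/(1+|x|)$.*

*Proof.* The inequality in (a) holds because $F(V'\times\mathbb R)=F(V')$. Suppose that $V$ does not split.

Assume first that $\Theta(x_0,t_0)>1$ for some $(x_0,t_0)\ne(0,0)$ with $t_0\le0$. Minimality and (F2) give $\Theta(x_0,t_0)=F(V)$. Comparing the two formulas for $\mathbf H$ on $V_t$, we get
$$t_0\sqrt{-2t}\;x^\perp=t\,x_0^\perp\qquad V\text{-a.e., for almost every }t<t_0 .$$
Using two values of $t$ gives $x_0^\perp=0$ and $t_0x^\perp=0$. Since $V$ does not split, $x_0=0$. Thus $t_0<0$, and $V$ is a cone. The same argument shows that its density is one at every nonzero point of its support. By Allard's theorem it is smooth there.

Otherwise, $\Theta\le1$ at all such points, and $V$ is smooth with multiplicity one. White's theorem at the points $(x_0,0)$ with $|x_0|=1$ bounds the curvature of $V_t$ on the unit sphere as $t\uparrow0$. After rescaling, this is the bound in (c).

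Now let $n\ge2$. Each component of $V$, or of its link, contributes at least $1$ to $F(V)<2$. So there is only one component. A connected link cannot be totally geodesic because $V$ is not flat, and this excludes cones when $n=2$.

If $n=1$, then $V$ is a multiple line, a union of at least three rays, or a smooth properly embedded curve. In the last case it solves $x''=-x+(x\cdot x')x'$, so it is planar, and it is the circle by [AL]. The least value is $3/2$, attained by three rays at equal angles. ∎

For a minimizer of type (b) or (c), we write $\Sigma$ for its regular part, and put
$$\Lambda=F(\Sigma),\qquad\mu=\rho\,\mathcal H^n|_\Sigma,\qquad\mathcal L=\Delta-x\cdot\nabla .$$
Note that $A\not\equiv0$.

## 3. The index

In Sections 3–5 we take $N=n+1$ and $n\ge2$. Let $\Sigma$ be of type (b) or (c). Its closure separates $\mathbb R^{n+1}$, so it has a unit normal $\nu$. Let $\kappa_i$ be the eigenvalues of $d\nu$. The shrinker equation reads
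$$H:=\sum_i\kappa_i=x\cdot\nu .$$
The second variation of $F$ is
$$Q(f)=\int_\Sigma\big(|\nabla f|^2-(|A|^2+1)f^2\big)\,d\mu .$$
With $L=\mathcal L+|A|^2+1$ and $\nu_e=e\cdot\nu$, we have $LH=2H$ and $L\nu_e=\nu_e$ [CM1]. Since $\Sigma$ does not split, $\nu_e\not\equiv0$ for $e\neq0$.

**Lemma 3.1.** *Either $\Sigma=\mathbb S^n(\sqrt n)$, or $Q$ is negative definite on an $(n+3)$-dimensional subspace $Z\subset C_c^\infty(\Sigma)$.*

*Proof. Type (c).* If $H$ does not change sign, then $\Sigma$ is $\mathbb S^k(\sqrt k)\times\mathbb R^{n-k}$ by [CM1, Theorem 0.17]. Since it does not split, it is the sphere.

Suppose that $H$ changes sign. Since $|A|$ is bounded, $Q$ is continuous on $W^{1,2}(\mu)$. This space contains $H$ and $\nu_e$, and $C_c^\infty(\Sigma)$ is dense in it. Let $h=\alpha H_++\beta H_-$, where $H_\pm$ are the positive and negative parts of $H$. Testing $LH=2H$ against $H_\pm$ gives $Q(h)=-2\int h^2\,d\mu$. Hence
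$$Q(h+\nu_e)=-\int(2h^2+2h\nu_e+\nu_e^2)\,d\mu=-\int h^2\,d\mu-\int(h+\nu_e)^2\,d\mu .$$
This is negative unless $\alpha=\beta=0$ and $e=0$. Approximation gives $Z$.

*Type (b).* Let $\Gamma\subset\mathbb S^n$ be the link, and let $\varphi>0$ solve $\Delta_\Gamma\varphi+|A_\Gamma|^2\varphi=\theta\varphi$. Simons [Si] proved that $\theta\ge n-1$. The functions $\nu_e$ solve the same equation with eigenvalue $0$, so they are orthogonal to $\varphi$.

With $r=|x|$, it follows that $g(r)\varphi$ and $\chi(r)\nu_e$ are $Q$-orthogonal for all $g,\chi\in C_c^\infty(0,\infty)$. For $e\ne0$, $Q(\chi\nu_e)$ is a positive multiple of $\int(\chi'^2-\chi^2)r^{n-1}e^{-r^2/2}dr$. Since $n\ge3$, this is negative for a suitable cutoff $\chi$ of the constant $1$. Also, $Q(g\varphi)$ is at most a positive multiple of
$$q(g)=\int_0^\infty\Big(g'^2-\frac{n-1}{r^2}g^2-g^2\Big)r^{n-1}e^{-r^2/2}\,dr .$$
It remains to find a two-dimensional space on which $q$ is negative definite.

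If $n\le4$, then $n-1$ exceeds the sharp Hardy constant $(n-2)^2/4$. So some $g\in C_c^\infty(0,\infty)$ has $\int(g'^2-(n-1)r^{-2}g^2)r^{n-1}dr<0$. Take two rescalings of $g$ with disjoint supports close to $0$.

If $n\ge5$, take $g=k/r$ with $k=\alpha+\beta r^2$. Integration by parts gives
$$q(g)=\int_0^\infty\big(k'^2-2k^2-2r^{-2}k^2\big)r^{n-3}e^{-r^2/2}\,dr .$$
For the probability measure proportional to $r^{n-3}e^{-r^2/2}dr$, the mean of $k'^2$ is $4\beta^2(n-2)$, which is twice the variance of $k$. So $q(g)<0$ for $k\ne0$. Since $n\ge5$, these functions can be cut off at $0$ and $\infty$ with arbitrarily small error in $q$. ∎

## 4. Boosting the distance function

Let $d$ be the signed distance to $\overline\Sigma$, with $\nabla d=\nu$ on $\Sigma$. For a set $Y$ we write $F(Y)=\int_Y\rho\,d\mathcal H^n$.

**Proposition 4.1.** *There are $1$-Lipschitz functions $d_a$ on $\mathbb R^{n+1}$, for $a\in\mathbb R^{n+1}$ with $|a|\le1$, with the following properties.*

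1. *The map $(a,w)\mapsto d_a(w)$ is continuous, and $|\nabla d_a|=1$ almost everywhere.*
2. *$d_0=d$, and $d_a\to d$ smoothly as $a\to0$, on compact subsets of the open set where $d$ is smooth.*
3. *If $|a|=1$, then $d_a(w)=-a\cdot w$.*
4. *$F(\{d_a=s\})\le\Lambda e^{-s^2/2}$ for all $a$ and $s$.*
5. *For each $r>0$, the supremum of $F(\{d_a=s\})$ over $|(a,s)|\ge r$ is less than $\Lambda$.*

*Proof.* Since $\Sigma$ lies in no hyperplane, (2.1) shows that
$$\text{every nonzero linear function takes both signs on }\Sigma.\tag{4.1}$$

**Construction.** Let $a=|a|e$ with $|e|=1$ and $|a|<1$, and put $\gamma=(1-|a|^2)^{-1/2}$. Define the Lorentz boost $B_a(w,s)=(z,t)$ by
$$z=w-(e\cdot w)e+\gamma(e\cdot w+|a|s)e,\qquad t=\gamma(s+a\cdot w).$$
It depends smoothly on $a$, and satisfies
$$|z|^2-t^2=|w|^2-s^2,\qquad t=a\cdot z+s/\gamma.\tag{4.2}$$
For fixed $w$, the function $s\mapsto t-d(z)$ increases at rate at least $\gamma(1-|a|)>0$. Let $d_a(w)$ be its unique zero. Thus $B_a$ maps the graph of $d_a$ onto the graph of $d$.

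The zero depends continuously on $(a,w)$, and (2) follows from the implicit function theorem. Since $B_a$ preserves the Minkowski form and $d$ is $1$-Lipschitz, so is $d_a$.

Every point of the graph of $d$, except possibly the vertex of a cone, is an endpoint of a null segment in that graph. For $z\notin\overline\Sigma$, use the segment to a nearest point; for $z\in\Sigma$, use a short normal segment. Boosts preserve null segments. Hence $|\nabla d_a|=1$ almost everywhere.

**The limit $|a|\to1$.** Let $a_j=|a_j|e_j\to e$, with $|a_j|<1=|e|$. Fix $(w,s)$ with $\pm(s+e\cdot w)>0$, and put $(z_j,t_j)=B_{a_j}(w,s)$. The component of $z_j$ orthogonal to $e_j$ is bounded, $\pm e_j\cdot z_j\to\infty$, and
$$t_j-e_j\cdot z_j=\gamma_j(1-|a_j|)(s-e_j\cdot w)\to0 .$$
So $z_j/|z_j|\to\pm e$ and $\pm t_j=|z_j|+o(1)$. By (4.1), choose $x\in\Sigma$ with $\pm e\cdot x>0$. For large $j$,
$$|d(z_j)|\le|z_j-x|=|z_j|-|e\cdot x|+o(1)<\pm t_j .$$
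Therefore $\pm(s-d_{a_j}(w))>0$. This proves that $d_{a_j}(w)\to-e\cdot w$. We take (3) as the definition when $|a|=1$. Since all the functions are $1$-Lipschitz, (1) follows.

**The area bound.** If $|a|=1$, then $F(\{d_a=s\})=e^{-s^2/2}$. Since $\Lambda>1$, it suffices to prove (4) and (5) for $|a|<1$.

Suppose that $d_a(w)=s$, and let $(z,t)=B_a(w,s)$, so that $t=d(z)$. Let $x\in\overline\Sigma$ be a nearest point to $z$. By (4.1), the vertex of a cone is not a nearest point to any $z\ne0$. So, apart from at most one $w$, we have $x\in\Sigma$. Then $z=x+t\nu(x)$ and $1+t\kappa_i(x)\ge0$ for all $i$. By (4.2),
$$t=\tau(x):=\frac{a\cdot x+s/\gamma}{1-a\cdot\nu(x)} .$$
Define a smooth map $\Psi:\Sigma\to\mathbb R^{n+1}$ by $B_a(\Psi,s)=(x+\tau\nu,\tau)$. We have shown that, up to one point, $\{d_a=s\}$ lies in the image under $\Psi$ of the set where all $1+\tau\kappa_i\ge0$.

Since $B_a$ preserves the Minkowski form, for each tangent vector $\xi$ we have
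$$|d\Psi(\xi)|^2=|\xi+\tau\,d\nu(\xi)+d\tau(\xi)\nu|^2-d\tau(\xi)^2=|\xi+\tau\,d\nu(\xi)|^2 .$$
In the same way, using the shrinker equation,
$$|\Psi|^2=s^2+|x+\tau\nu|^2-\tau^2=s^2+|x|^2+2\tau\sum_i\kappa_i .$$
The area formula now gives
$$F(\{d_a=s\})\le e^{-s^2/2}\int_\Sigma\prod_{i=1}^n\Big[(1+\tau\kappa_i)_+\,e^{-\tau\kappa_i}\Big]\,d\mu.\tag{4.3}$$
The function $(1+y)_+e^{-y}$ is at most $1$, and is bounded away from $1$ outside each neighbourhood of $y=0$. This proves (4).

For (5), suppose that $F(\{d_{a_j}=s_j\})\to\Lambda$ and $a_j\to a$. Then $s_j\to0$ by (4), and $\liminf|\tau_j(x)|\ge|a\cdot x|/2$. Fatou's lemma in (4.3) forces $a\cdot x=0$ on the nonempty open set $\{A\ne0\}$. That set does not lie in a hyperplane, so $a=0$. ∎

## 5. Proof of Theorem A

We argue by induction on $n$. Lemma 2.1 when $n=2$, and the induction hypothesis when $n>2$, give
$$\Lambda(n,n+1)\le\lambda_n<\Lambda(n-1,n).$$
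So every minimizer $\Sigma$ is of type (b) or (c). Suppose that $\Sigma$ is not the round sphere, and let $Z$ be given by Lemma 3.1. We will construct a shrinker with $1<F<\Lambda$, which is a contradiction.

Fix a smooth even function $W$ with $W(u)=\frac12(1-u^2)^2$ on $[-1,1]$ and $1\le W''\le C$ outside this interval. On the Hilbert space $\mathcal X=W^{1,2}(\mathbb R^{n+1},\rho\,dx)$ define, for $0<\varepsilon\le1$,
$$E_\varepsilon(u)=\int e_\varepsilon(u)\,\rho\,dx,\qquad e_\varepsilon(u)=\frac34\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big).$$
This functional is $C^1$ and coercive. It satisfies the Palais–Smale condition, because $W'$ is Lipschitz and $\mathcal X$ embeds compactly in $L^2(\rho\,dx)$.

**Step 1. The family.** For $p=(a,c)$ with $|a|\le1$ and $c\in\mathbb R$, put
$$u_p=\tanh\frac{d_a-c}{\varepsilon}.$$
If $a_j\to a$, then $\nabla d_{a_j}\to\nabla d_a$ weakly in $L^2(\rho\,dx)$. The norms are equal, so the convergence is strong. Hence $p\mapsto u_p$ is continuous into $\mathcal X$.

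Since $|\nabla d_a|=1$, the two terms of $e_\varepsilon(u_p)$ are equal, and
$$e_\varepsilon(u_p)=\psi_\varepsilon(d_a-c),\qquad\psi_\varepsilon(s)=\frac3{4\varepsilon}\cosh^{-4}(s/\varepsilon).$$
The function $\psi_\varepsilon$ is a probability density. The coarea formula gives
$$E_\varepsilon(u_p)=\int\psi_\varepsilon(s-c)\,F(\{d_a=s\})\,ds\le\Lambda.\tag{5.1}$$

Let $\mathcal P=\{|a|\le1\}\times[-R,R]$. By Proposition 4.1(3), (4) and the bound $|d_a(x)|\le C+|x|$, we can fix $R>1$, independent of $\varepsilon$, such that
$$E_\varepsilon(u_p)\le1\ \text{ on }\partial\mathcal P,\qquad c\int u_p\,\rho\,dx<0\ \text{ when }|c|=R .$$
Call a continuous map $U:\mathcal P\to\mathcal X$ *admissible* if $U(p)=u_p$ on $\partial\mathcal P$. Put
$$\omega_\varepsilon=\inf_{U\text{ admissible}}\ \max_{p\in\mathcal P}E_\varepsilon(U(p)).$$

**Step 2. We have $\liminf_{\varepsilon\to0}\omega_\varepsilon>1$.** Define
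$$\mathbf m(u)=-\Big(\int xu\rho\,dx,\ \int u\rho\,dx\Big)\in\mathbb R^{n+1}\times\mathbb R .$$
If $|a|=1$, then $-u_p$ is a strictly increasing function of $a\cdot x$. So the first component of $\mathbf m(u_p)$ has positive inner product with $a$. If $|c|=R$, the second component has the sign of $c$. Thus on $\partial\mathcal P$ the linear homotopy from $\mathbf m(u_p)$ to $p$ avoids $0$. By degree theory, every admissible family contains a function with $\mathbf m(u)=0$.

If the claim fails, there are $\varepsilon_j\to0$ and $u_j$ with $\mathbf m(u_j)=0$ and $\limsup E_{\varepsilon_j}(u_j)\le1$. By the Modica–Mortola compactness and lower semicontinuity theorem [Mo], a subsequence converges in $L^1_{\rm loc}$ to $u=2\cdot\mathbf 1_\Omega-1$, where $F(\partial^*\Omega)\le1$. The $u_j$ are bounded in $L^2(\rho\,dx)$, so $\mathbf m(u)=0$. Hence $\Omega$ has Gaussian measure $\frac12$ and barycentre $0$.

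By the Gaussian isoperimetric inequality and its equality case [CK], a set of measure $\frac12$ has $F(\partial^*\Omega)\ge1$, with equality only for half-spaces. A half-space has nonzero barycentre, so we have a contradiction.

**Step 3. We have $\limsup_{\varepsilon\to0}\omega_\varepsilon<\Lambda$.** Give $Z$ the Euclidean norm $\|f\|^2=-Q(f)$. Let $\pi$ be the nearest-point projection to $\Sigma$, and let $\zeta$ be a cutoff function with small support that equals $1$ near $0$. For $f\in Z$ put
$$\phi_f=\mathrm{id}+\zeta(d)\,(f\nu)\circ\pi .$$
For small $f$ this is a diffeomorphism. It is the identity outside a fixed compact set, near which $d$ is smooth.

Put $G_{p,\varepsilon}(f)=E_\varepsilon(u_p\circ\phi_f^{-1})$. Changing variables gives
$$G_{p,\varepsilon}(f)=\int\psi_\varepsilon(d_a-c)\,\frac{1+|D\phi_f^{-\mathsf T}\nabla d_a|^2}{2}\,\det D\phi_f\;\rho(\phi_f)\,dx .$$
Let $(p,\varepsilon)\to0$. By Proposition 4.1(2) and the coarea formula, the Hessian of $G_{p,\varepsilon}$ converges, uniformly for small $f$, to the Hessian of
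$$G(f)=\int_\Sigma\Big(1+\frac12\sum_i\frac{f_i^2}{(1+f\kappa_i)^2}\Big)\prod_i(1+f\kappa_i)\;e^{-fH-f^2/2}\,d\mu .$$
Here $f_i$ are the derivatives of $f$ in principal directions. Expanding gives $G(f)=\Lambda+\frac12Q(f)+O(\|f\|^3)$.

Consequently there are $\delta>0$ and $r\in(0,\frac14)$ such that, for all small $\varepsilon$,
$$G_{p,\varepsilon}(f)\le E_\varepsilon(u_p)+\langle g(p),f\rangle-\tfrac14\|f\|^2\qquad\text{when }|p|\le2r,\ \|f\|\le\delta.\tag{5.2}$$
Here $g(p)=\nabla G_{p,\varepsilon}(0)\in Z$ is continuous in $p$. By (5.1) and Proposition 4.1(5), there is $\eta\in(0,\delta^2/8)$ such that, for all small $\varepsilon$,
$$E_\varepsilon(u_p)\le\Lambda-2\eta\qquad\text{when }|p|\ge r.\tag{5.3}$$

Fix such an $\varepsilon$. The parameter $p$ has dimension $n+2$, while $\dim Z=n+3$. By smoothing and Sard's theorem, there is a continuous, nowhere vanishing map $\tilde g$ on $\{|p|\le2r\}$ with $\|\tilde g-g\|\le\eta/\delta$. Choose a continuous $\chi:\mathcal P\to[0,1]$ that equals $1$ for $|p|\le r$ and $0$ for $|p|\ge2r$. Put
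$$f(p)=-\delta\chi(p)\frac{\tilde g(p)}{\|\tilde g(p)\|},\qquad U(p)=u_p\circ\phi_{f(p)}^{-1},$$
where $f(p)=0$ for $|p|\ge2r$.

The family $U$ is admissible, and $\langle g(p),f(p)\rangle\le\eta$. For $|p|\le r$, (5.1) and (5.2) give $E_\varepsilon(U(p))\le\Lambda+\eta-\delta^2/4\le\Lambda-\eta$. For $|p|\ge r$, the same bound follows from (5.2) and (5.3). So $\omega_\varepsilon\le\Lambda-\eta$.

**Step 4. A smaller shrinker.** For small $\varepsilon$, Step 2 shows that $\omega_\varepsilon$ exceeds the maximum energy on $\partial\mathcal P$. The minimax principle [Wi, Chapter 2] gives a critical point $v_\varepsilon$ with $E_\varepsilon(v_\varepsilon)=\omega_\varepsilon$. It is a smooth solution of
$$-\varepsilon\Delta v+\varepsilon^{-1}W'(v)=-\varepsilon\,x\cdot\nabla v .$$
Testing with $(\pm v_\varepsilon-1)_+$ shows that $|v_\varepsilon|\le1$. Multiplying by $\rho\,X\cdot\nabla v_\varepsilon$ and integrating by parts gives, for $X\in C_c^1$,
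$$\int\Big[e_\varepsilon(v_\varepsilon)(\operatorname{div}X-x\cdot X)-\tfrac34\varepsilon\,DX(\nabla v_\varepsilon,\nabla v_\varepsilon)\Big]\rho\,dx=0.\tag{5.4}$$
Taking for $X$ radial cutoffs of $x$ with uniformly bounded derivative, we obtain
$$\int|x|^2e_\varepsilon(v_\varepsilon)\,\rho\,dx\le C(n)\,\omega_\varepsilon.\tag{5.5}$$

We now use the theorem of Hutchinson and Tonegawa [HT], in the version with an advection term due to Tonegawa and Tsukamoto [TT, Theorem 2.1]. It applies to uniformly bounded solutions of $-\varepsilon\Delta v+\varepsilon^{-1}W'(v)=\varepsilon\,b\cdot\nabla v$ with locally bounded energy, where $b$ is a fixed smooth vector field. Along a subsequence $\varepsilon\to0$, it gives two conclusions:

* the difference $\frac\varepsilon2|\nabla v_\varepsilon|^2-\varepsilon^{-1}W(v_\varepsilon)$ tends to $0$ in $L^1_{\rm loc}$;
* the varifolds with weight $e_\varepsilon(v_\varepsilon)\,dx$ and planes $(\nabla v_\varepsilon)^\perp$ converge to an integral $n$-varifold $V'$.

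In the limit, (5.4) becomes (1.1). By (5.5), $F(V')=\lim\omega_\varepsilon$. Steps 2 and 3 show that $V'$ is a shrinker with $1<F(V')<\Lambda$. This contradiction proves that the sphere is the only minimizer, and so $\Lambda(n,n+1)=\lambda_n$.

**Step 5. The gap above the sphere.** Let $V_j$ be non-flat shrinkers with $F(V_j)\to\lambda_n$. By compactness they converge to the unique minimizer. By Allard's theorem, the convergence is smooth in the ball of radius $2\sqrt n$. For large $j$, the part of $V_j$ in this ball is a closed convex shrinker, so it is the round sphere by [Hu]. Any remaining part would be a shrinker and would add at least $1$ to $F(V_j)$. Hence $V_j$ is the sphere for large $j$, which gives $\delta_n$. ∎

## 6. Proof of Theorem B

By Lemma 2.1 and induction on $n$, it suffices to prove $\Lambda\ge\lambda_*$ for a minimizer $\Sigma\subset\mathbb R^N$ of type (b) or (c). We treat the two types together.

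* In type (c), put $M=\Sigma$.
* In type (b), put $m=n-1\ge2$ and $M=\Sigma\cap\mathbb S^{N-1}(\sqrt m)$. Here $\mathcal L$ denotes $\Delta_M$. On $M$ it agrees with the operator $\mathcal L$ of $\Sigma$ applied to $0$-homogeneous functions.

In both cases $\mathcal Lx=-x$ on $M$. We keep $A$ for the second fundamental form of $\Sigma$. In type (b) it restricts to that of $M$ in the sphere. Let $T_y$ and $\Pi_y=I-T_y$ be the projections onto the tangent and normal spaces of $\Sigma$ at $y$.

Let $P_t$ be the heat semigroup of $\mathcal L$ on $M$. The manifold $M$ is proper, and $\mathcal L(1+|x|^2)^j\le C_j(1+|x|^2)^j$ for each $j$. So the maximum principle and Duhamel's formula hold for functions of polynomial growth. In particular, $P_t1=1$ and $P_tx=e^{-t}x$.

By Lemma 2.1, $S=\max_M|A|^2>0$ is attained at some point $x_*$.

### 6.1 Curvature

Let $A_\alpha$ be the shape operators in an orthonormal normal frame. Simons' identity ([LW, Proposition A.1] in type (c), [Si] in type (b)) reads
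$$\tfrac12\mathcal L|A|^2=|\nabla^MA|^2+|A|^2-\sum_{\alpha,\beta}\big(\langle A_\alpha,A_\beta\rangle^2+|[A_\alpha,A_\beta]|^2\big).$$
By the matrix inequality of Li and Li [LL], the sum is at most $\frac32|A|^4$. Evaluating at $x_*$ gives $S\ge\frac23$. Also $\mathcal L|A|^2\ge-(3S-2)|A|^2$, so
$$P_t|A|^2(x_*)\ge S\,e^{-(3S-2)t}.\tag{6.1}$$

### 6.2 Curvature forces normal displacement

Define
$$v(x,t)=P_t\big[\,y\mapsto|\Pi_x(y-e^{-t}x)|^2\,\big](x).$$

**Lemma 6.1.** *For all $x\in M$ and $t>0$,*
$$v(x,t)\ge4\int_0^t\!\!\int_0^se^{-3(t-s)-4S(s-r)}\,P_r|A|^2(x)\,dr\,ds .$$

*Proof.* Fix $x$, and put $D(y)=\operatorname{tr}(\Pi_xT_y)\ge0$. Differentiate $T=\sum e_i\otimes e_i$ twice. By the Codazzi equation and the identity $\nabla_i^\perp\mathbf H=A(y^\top,e_i)$, the mixed tangential–normal terms cancel against the drift. This leaves
$$\mathcal LT=2\sum_{i,j}A_{ij}\otimes A_{ij}-2\sum_{i,j,k}\langle A_{ik},A_{jk}\rangle\,e_i\otimes e_j .$$
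We have $\operatorname{tr}(T_x\Pi_y)=n-\operatorname{tr}(T_xT_y)=D$. So $|\Pi_x\xi|^2\ge(1-D)|\xi|^2$ for every vector $\xi$ normal at $y$. Also, the matrix $\langle\Pi_xe_i,e_j\rangle$ is nonnegative and has trace $D$. Therefore
$$\mathcal LD\ge2(1-D)|A|^2-2D|A|^2\ge2|A|^2-4SD .$$
Since $D(x)=0$, it follows that
$$P_sD(x)\ge2\int_0^se^{-4S(s-r)}P_r|A|^2(x)\,dr.\tag{6.2}$$

Now put $g(y)=|\Pi_xy|^2$. Since $P_tx=e^{-t}x$, we have $v(x,t)=P_tg(x)-e^{-2t}g(x)$.

In type (c), $\mathcal Lg=2D-2g$. In type (b), the tangent projection of $M$ is $T_y-y\otimes y/m$, so $\mathcal Lg=2D-(2+\frac2m)g$; moreover $g(x)=0$. Since $v\ge0$ and $m\ge2$, in both cases
$$\partial_tv\ge2P_tD(x)-3v,\qquad v(x,0)=0 .$$
Integrate this inequality and insert (6.2). ∎

### 6.3 Normal displacement costs entropy

**Lemma 6.2.** *There is a smooth positive kernel $K_t(x,y)$ on $M$ such that $K_t(x,y)\,dy\to\delta_x$ as $t\downarrow0$, $\int_MK_t(x,y)\,dy\le\Lambda$, and*
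$$(\partial_t-\mathcal L_x)K_t\ge\frac{e^{-5t/3}}{4t^2}\,|\Pi_x(y-e^{-t}x)|^2\,K_t\qquad\text{for }0<t\le\tfrac45.\tag{6.3}$$
*Here $dy$ is the unweighted volume measure of $M$.*

*Proof.* For both kernels below, the convergence to $\delta_x$ holds locally uniformly in $x$, because $M$ is smooth and embedded with at most Euclidean volume growth.

*Type (c).* Put $\theta=1-e^{-2t}$, $\xi=y-e^{-t}x$, and
$$K_t=(2\pi\theta)^{-n/2}e^{-|\xi|^2/2\theta}.$$
Its integral is at most $\Lambda$ by (F2). For an ambient function $f$ we have $\mathcal Lf=\operatorname{tr}(T_x\operatorname{Hess}f)-df(x)$. Hence
$$\frac{\partial_tK}{K}=-\frac{ne^{-2t}}\theta-\frac{e^{-t}x\cdot\xi}\theta+\frac{e^{-2t}|\xi|^2}{\theta^2},\qquad\frac{\mathcal L_xK}{K}=-\frac{ne^{-2t}}\theta-\frac{e^{-t}x\cdot\xi}\theta+\frac{e^{-2t}|T_x\xi|^2}{\theta^2}.$$
The difference is $|\Pi_x\xi|^2/(4\sinh^2t)$. Since $\sinh t\le te^{t^2/6}$, this gives (6.3).

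*Type (b).* Let $k(z,\tau)$ be the heat kernel of the unit sphere $\mathbb S^m$, where $z$ is the cosine of the distance. It solves $\partial_\tau k=\Delta_mk$, with $\Delta_m=(1-z^2)\partial_z^2-mz\partial_z$. Primes will denote $z$-derivatives. We claim that
$$k''\ge\frac{m}{2(e^{m\tau}-1)}\cdot\frac{m+2}{2(e^{(m+2)\tau}-1)}\,k.\tag{6.4}$$

To prove this, let $h$ solve the same equation with initial value $e^{bz}$, where $b>0$. Let $\beta=\beta_m(\tau)$ solve $\dot\beta=-m\beta-2\beta^2$ with $\beta(0)=b$. Differentiating the equation for $h$ gives $\partial_\tau h'=\Delta_{m+2}h'-mh'$. So $w=h'-\beta h$ vanishes at $\tau=0$ and satisfies
$$(\partial_\tau-\Delta_{m+2}+m+2z\beta)\,w=2(1-z)\beta^2h\ge0 .$$
The maximum principle on $\mathbb S^{m+2}$ gives $h'\ge\beta_mh$.

The function $e^{m\tau}h'/b$ solves the heat equation on $\mathbb S^{m+2}$ with initial value $e^{bz}$. So the same argument gives $h''\ge\beta_{m+2}h'$. Normalize $h$ to have integral one and let $b\to\infty$. Then $h\to k$ smoothly for $\tau>0$, and $\beta_j\to j/(2(e^{j\tau}-1))$. This proves (6.4).

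Now put $z=x\cdot y/m$ and $K_t(x,y)=m^{-m/2}k(z,t/m)$. As a function of $x\in M$,
$$\Delta z=-z,\qquad|\nabla z|^2=\frac{1-z^2}m-\frac{|\Pi_xy|^2}{m^2}.$$
Therefore
$$(\partial_t-\Delta_x)K_t=\frac{k''}{m^2k}\,|\Pi_xy|^2K_t\ge0.\tag{6.5}$$
The function $\ell(t)=t/(e^t-1)$ is decreasing, and $\ell(t)\ge e^{-t/2-t^2/24}$. By (6.4) and $m\ge2$, for $t\le\frac45$ we have
$$\frac{k''}{m^2k}\ge\frac{\ell(t)\,\ell((1+\frac2m)t)}{4t^2}\ge\frac{\ell(t)\,\ell(2t)}{4t^2}\ge\frac{e^{-3t/2-5t^2/24}}{4t^2}\ge\frac{e^{-5t/3}}{4t^2}.$$
Since $\Pi_xx=0$, this is (6.3).

Finally, exchange $x$ and $y$ in (6.5) and integrate in $y$. This shows that $\int_MK_t\,dy$ is nondecreasing in $t$. Its limit as $t\to\infty$ is $\operatorname{Vol}(M)/\operatorname{Vol}(\mathbb S^m(\sqrt m))=\Lambda$. ∎

### 6.4 Conclusion

Put $t_*=3/(8S)$. Since $S\ge\frac23$, we have $t_*\le\frac9{16}<\frac45$.

For $0\le f\in C_c(M)$, the function $\int K_t(x,y)f(y)\,dy$ is a supersolution with initial value $f$. So it is at least $P_tf(x)$ for $t\le t_*$. By monotone convergence, this inequality holds for every continuous $f\ge0$. Thus, by (6.3), the function $u(x,t)=\int_MK_t(x,y)\,dy$ satisfies
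$$(\partial_t-\mathcal L)u\ge\frac{e^{-5t/3}}{4t^2}\,v,\qquad u(\cdot,0)=1,\qquad u\le\Lambda .$$
Apply Duhamel's formula at $(x_*,t_*)$, followed by Lemma 6.1 and (6.1). This gives
$$\begin{aligned}\Lambda-1&\ge\iiint_{0<r<s<t<t_*}e^{-\frac53t-3(t-s)-4S(s-r)}\,P_{t_*-t+r}|A|^2(x_*)\,\frac{dr\,ds\,dt}{t^2}\\&\ge S\iiint_{0<r<s<t<t_*}e^{-\Phi}\,\frac{dr\,ds\,dt}{t^2},\end{aligned}$$
where
$$\Phi=\tfrac53t+3(t-s)+4S(s-r)+(3S-2)(t_*-t+r).$$

The measure $t^{-2}\,dr\,ds\,dt$ on this region has mass $t_*/2$. After normalization, $t$ has mean $t_*/2$, and each of $r$, $s-r$ and $t-s$ has mean $t_*/6$. So the mean of $\Phi$ is
$$t_*\Big(\frac56+\frac12+\frac{2S}3+\frac23(3S-2)\Big)=\frac{8St_*}3=1 .$$
Jensen's inequality now gives
$$\Lambda-1\ge\frac{St_*}{2}\,e^{-1}=\frac3{16e}.$$
This proves Theorem B. ∎

## References

[AL] U. Abresch, J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Differential Geom. 23 (1986).

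[Al] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[BW1] J. Bernstein, L. Wang, *A sharp lower bound for the entropy of closed hypersurfaces up to dimension six*, Invent. Math. 206 (2016).

[BW2] J. Bernstein, L. Wang, *A topological property of asymptotically conical self-shrinkers of small entropy*, Duke Math. J. 166 (2017).

[CK] E. Carlen, C. Kerce, *On the cases of equality in Bobkov's inequality and Gaussian rearrangement*, Calc. Var. 13 (2001).

[CLY] S.-Y. Cheng, P. Li, S.-T. Yau, *Heat equations on minimal submanifolds and their applications*, Amer. J. Math. 106 (1984).

[CIMW] T. H. Colding, T. Ilmanen, W. P. Minicozzi II, B. White, *The round sphere minimizes entropy among closed self-shrinkers*, J. Differential Geom. 95 (2013).

[CM1] T. H. Colding, W. P. Minicozzi II, *Generic mean curvature flow I: generic singularities*, Ann. of Math. 175 (2012).

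[CM2] T. H. Colding, W. P. Minicozzi II, *Complexity of parabolic systems*, Publ. Math. IHÉS 132 (2020).

[GL] J. Ge, F. Li, *Volume gap for minimal submanifolds in spheres, II*, arXiv:2608.21144.

[Gu] M. Guaraco, *Min–max for phase transitions and the existence of embedded minimal hypersurfaces*, J. Differential Geom. 108 (2018).

[HW] O. Hershkovits, B. White, *Sharp entropy bounds for self-shrinkers in mean curvature flow*, Geom. Topol. 23 (2019).

[Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[HT] J. Hutchinson, Y. Tonegawa, *Convergence of phase interfaces in the van der Waals–Cahn–Hilliard theory*, Calc. Var. 10 (2000).

[Il] T. Ilmanen, *Singularities of mean curvature flow of surfaces*, preprint, 1995.

[IW] T. Ilmanen, B. White, *Sharp lower bounds on density for area-minimizing cones*, Camb. J. Math. 3 (2015).

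[KZ] D. Ketover, X. Zhou, *Entropy of closed surfaces and singular self-shrinkers*, J. Differential Geom. 110 (2018).

[LL] A.-M. Li, J. Li, *An intrinsic rigidity theorem for minimal submanifolds in a sphere*, Arch. Math. 58 (1992).

[LW] H. Li, Y. Wei, *Classification and rigidity of self-shrinkers in the mean curvature flow*, J. Math. Soc. Japan 66 (2014).

[LZ] F. Li, Y. Zhao, *Gaussian-weighted curvature gaps for self-shrinkers*, arXiv:2606.14360.

[MN] F. C. Marques, A. Neves, *Morse index and multiplicity of min-max minimal hypersurfaces*, Camb. J. Math. 4 (2016).

[Mo] L. Modica, *The gradient theory of phase transitions and the minimal interface criterion*, Arch. Rational Mech. Anal. 98 (1987).

[OA] OpenAI, *The Solomon–Yau least-volume theorem*, preprint, September 2026, github.com/openai/math.

[Si] J. Simons, *Minimal varieties in Riemannian manifolds*, Ann. of Math. 88 (1968).

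[St] A. Stone, *A density function and the structure of singularities of the mean curvature flow*, Calc. Var. 2 (1994).

[TT] Y. Tonegawa, Y. Tsukamoto, *A diffused interface with the advection term in a Sobolev space*, arXiv:1904.00525.

[Wa] S. Wang, *Entropy rigidity for self-shrinking two-spheres in arbitrary codimension*, arXiv:2612.04083.

[W1] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).

[W2] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).

[Wi] M. Willem, *Minimax Theorems*, Birkhäuser, 1996.

[Zh] J. J. Zhu, *On the entropy of closed hypersurfaces and singular self-shrinkers*, J. Differential Geom. 114 (2020).
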